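\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Concentration and roughness of elastic manifolds.]{Polynomially subgaussian concentration and roughness of random elastic manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{elastic manifolds, minimal surfaces in random environment, concentration, roughness exponent, coarse graining}
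\subjclass{Primary: 82B44; Secondary: 82B24, 60K35}

\maketitle

\begin{abstract}
We consider an elastic manifold of dimension $d\leq 3$ and arbitrary codimension in a random medium with short range correlations, at zero or positive temperature. For a box of side $L$ we prove that the free energy concentrates exponentially on the scale $L^{d/2-2\ep}$, where $\ep>0$ is an absolute constant. We deduce that the maximal height of the manifold is $O(L^{(4-d)/4-\ep})$. Thus the energy and roughness exponents lie strictly below the gaussian bounds $d/2$ and $(4-d)/4$. In particular an interface in three dimensions has roughness exponent strictly less than $1/2$.
\end{abstract}

\section{Introduction.}

Let $\Lambda=\{1,\dots,L-1\}^d$. By a \emph{surface} we mean a function $\phi:\ZZ^d\to\RR^n$ which vanishes outside $\Lambda$. Each site $v$ carries a random potential $\eta_v:\RR^n\to\RR$. The potentials are i.i.d., and each is stationary with finite range of dependence (see Definition \ref{admissible}). The energy of a surface is
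\[
  H(\phi)=\frac12\sum_{\{u,v\}:\,u\sim v}|\phi_u-\phi_v|^2+\sum_{v\in\Lambda}\eta_v(\phi_v).
\]
At inverse temperature $\beta\in(0,\infty)$ the Gibbs measure and the free energy are
\[
  d\mu=\frac1Z e^{-\beta H(\phi)}\prod_{v\in\Lambda}d\phi_v,\qquad F=-\frac1\beta\log Z.
\]
We also allow $\beta=\infty$. Then $F=\min H$, the measure $\mu$ is the point mass at a measurably chosen minimizer, and $1/\beta=0$. Whenever $\phi$ appears under $\P$ or $\E$, it is sampled from $\mu$. This is the random elastic manifold. For $d=1$ it is a directed polymer with gaussian steps, and for $d=2$, $n=1$ it is the standard model of a domain wall in a three-dimensional magnet with random bonds \cite{HH}.

The basic problem is to find the exponents $\chi$ and $\xi$ defined, informally, by
\[
  \Var F\approx L^{2\chi},\qquad |\phi_v|\approx L^{\xi}\quad\text{for $v$ in the bulk}.
\]
A balance of elastic and potential energy suggests the relation $\chi=2\xi+d-2$. Since $F$ depends on about $L^d$ independent potentials, one has the \emph{gaussian bound} $\chi\leq d/2$, which corresponds to $\xi\leq(4-d)/4$. Both inequalities are expected to be strict when $d\leq3$. For $n=1$ the predicted roughness exponents in dimensions $d=1,2,3$ are $2/3$, about $0.41$ and about $0.22$ (\cite{HH}, \cite{Fi}, \cite{Mi}), while the gaussian bounds are $3/4$, $1/2$ and $1/4$.

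The rigorous theory is due to Dembin, Elboim, Hadas and Peled \cite{DEHP}, who work at zero temperature. For $d\leq3$ they establish versions of the scaling relation, the bound $O(L^{d/2})$ for the energy fluctuations, and bounds on the heights corresponding to $(4-d)/(4+n)\leq\xi\leq(4-d)/4$. They also prove that the surface is localized for $d\geq5$. For $d=2,3$ we know of no improvement of either upper exponent, and the purpose of this paper is to give one.

For paths, the gaussian bound was first beaten by Benjamini, Kalai and Schramm \cite{BKS}, who gained a logarithm in the variance of first passage percolation. Bena\"im and Rossignol \cite{BR} obtained exponential tails on that scale. Alexander and Zygouras \cite{AZ} proved exponential concentration on the scale $(N/\log N)^{1/2}$ for directed polymers of length $N$. Their key step is to translate the polymer over a long distance at a cost which is negligible on the gaussian scale. No single location in the medium can then be responsible for much of the fluctuation. Dembin and Garban \cite{DG} gained a logarithm in a similar way for lattice minimal cutsets with free boundary. A power has recently been gained for rotationally invariant first passage percolation, by Basu, Sidoravicius and Sly \cite{BSS} in the plane and by Armstrong and Bou-Rabee \cite{ABR} in all dimensions. Both use induction on scales, and the idea of repeating the translation argument at every scale appears in \cite{ABR}.

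Surfaces present a difficulty which paths do not. A piece of path meets the rest of the path at two points. A piece of surface over a block of side $\ell$ meets the rest along about $\ell^{d-1}$ sites. Cutting the surface into such pieces therefore produces errors of order $\ell^{d-1}$, which is at least $\ell^{d/2}$ once $d\geq2$. Our first result is that a power can be gained nonetheless.

\begin{theorem}\label{conc}
There is an absolute constant $\ep>0$ with the following property. Let $d\leq3$, $n\geq1$, $\beta\in(0,\infty]$, and let the disorder be admissible. Then there exist $K_0,K_1>0$ such that
\[
  \P\left(|F-\E F|>t\,L^{\frac d2-2\ep}\right)\leq K_0e^{-K_1t}
\]
for all $L\geq2$ and $t>0$.
\end{theorem}

We follow \cite{AZ} in using cheap translations, and in passing through a variance inequality for $e^{\theta F/2}$. There are two new ingredients. First, we never cut the surface: the quantity we follow through the scales is the conditional variance of the full free energy given the disorder outside a cube. Second, in place of a modified Poincar\'e inequality we use the fact that adjacent pieces of a surface cannot lie at very different heights. This rules out near equality in the Efron--Stein inequality.

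A local form of Theorem \ref{conc} yields our second result.

\begin{theorem}\label{rough}
In the setting of Theorem \ref{conc}, and with the same $\ep$, there exist $K_2,K_3>0$ such that for all $L\geq 2$, all cubes $Q\subset\ZZ^d$ of side $r$, and all $t>0$,
\[
  \P\left(\max_{u,v\in Q}|\phi_u-\phi_v|>t\,r^{\frac{4-d}4-\ep}\right)\leq K_2e^{-K_3t^2}.
\]
In particular $\E\max_v|\phi_v|=O(L^{(4-d)/4-\ep})$.
\end{theorem}

The constant $\ep$ is very small, and we do not approach the predicted exponents. For $d=1$ the theorems are analogous to the results of \cite{BSS} and \cite{ABR}; the main cases here are $d=2$ and $d=3$.

By a principle of Chatterjee \cite{Ch}, Theorem \ref{conc} implies that the surface is chaotic under polynomially small perturbations of the medium.

\begin{corollary}\label{chaos}
Let $d\leq3$ and let the disorder be smoothed white noise, with covariance $\Gamma(x)=\E[\eta_v(0)\eta_v(x)]$. Let $\eta'$ be an independent copy of $\eta$. Given $\eta$ and $\eta'$, sample $\phi$ and $\phi^t$ independently from the Gibbs measures for $\eta$ and $e^{-t}\eta+(1-e^{-2t})^{1/2}\eta'$. Then there exists $K_4$ such that
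\[
  \frac1{L^d}\,\E\sum_{v\in\Lambda}\Gamma(\phi_v-\phi^t_v)\leq\frac{K_4}{t\,L^{4\ep}}\qquad\text{for all } L\geq 2,\ 0<t\leq1.
\]
\end{corollary}

Section \ref{prelim} contains the definition of the disorder and the basic estimates on resampling and translating it. In Section \ref{gain} we show that the variance per unit volume drops by a fixed factor at each scale. In Section \ref{proofs} we deduce the results above. Section \ref{greenproof} contains the proof of a lemma on the Green function stated in Section \ref{prelim}.

Throughout, $d\leq3$ and $C$ denotes an absolute constant. Constants $K$ and $c$ are positive and may depend on $n$, $\beta$ and the law of the disorder, but not on $L$ or on any cube. All three may change from line to line.

\section{Preliminary Results on Resampling and Translations.}\label{prelim}

\begin{definition}\label{admissible}
Let $\omega_v$, $v\in\ZZ^d$, be independent copies of either white noise on $\RR^n$ or a homogeneous Poisson process on $\RR^n$ with i.i.d. marks. Let $\eta_v(x)=U(\omega_v(x+\cdot))$, where $U$ is measurable and depends only on the restriction of its argument to the unit ball. The disorder is \emph{admissible} if $\eta_v$ is a.s. continuous and one of the following holds:
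\begin{itemize}
\item[(i)] $U$ is bounded;
\item[(ii)] $\omega_v$ is white noise and $\eta_v(x)=\int b(y-x)\,\omega_v(dy)$ for a Lipschitz function $b$ supported in the unit ball.
\end{itemize}
\end{definition}

We call (ii) \emph{smoothed white noise}; it is the main example in \cite{DEHP}. In both cases $\eta_v$ grows at most linearly, so $F$ is finite and minimizers exist.

A \emph{cube of side $r$} is a translate of $\{1,\dots,r\}^d$, not necessarily contained in $\Lambda$. It is \emph{dyadic} if $r$ is a power of $2$, whatever its position. For finite $B\subset\ZZ^d$ we write $\P_B$, $\E_B$, $\Var_B$ and $\|\cdot\|_{q,B}$ for probability, expectation, variance and $L^q$ norm conditional on $(\omega_v)_{v\notin B}$. Put
\[
  \Delta_B=F-\E_BF,\qquad V_B=\E_B\Delta_B^2.
\]
There is a constant $\kappa$, depending only on the disorder, such that
\begin{equation}\label{subg}
  \E_Be^{\theta\Delta_B}\leq e^{\kappa\theta^2|B|}\qquad\text{for all }\theta\in\RR.
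\end{equation}
In case (i) this is the Azuma--Hoeffding inequality, since a change in one $\omega_v$ changes $F$ by at most $2\sup|U|$. In case (ii) it is gaussian concentration, since $F$ is a Lipschitz function of $(\omega_v)_{v\in B}$ with constant $\|b\|_2|B|^{1/2}$. In particular $V_B\leq2\kappa|B|$.

Suppose $Q$ is partitioned into blocks $B_1,\dots,B_N$. Under $\P_Q$ we have the orthogonal Hoeffding decomposition $\Delta_Q=\sum_{S\neq\emptyset}f_S$. Here $f_S$ depends only on the blocks with indices in $S$, and has mean zero in each of them. We write
\begin{equation}\label{hoeff}
  \Delta_Q=\sum_{i=1}^Nf_i+\rho,\qquad f_i=f_{\{i\}}=\E_{Q\setminus B_i}\Delta_{B_i}.
\end{equation}
Since $\E_QV_{B_i}=\sum_{S\ni i}\|f_S\|_{2,Q}^2$, the defect in the Efron--Stein inequality is
\begin{equation}\label{defect}
  D:=\sum_{i=1}^N\E_QV_{B_i}-V_Q=\sum_{S\neq\emptyset}(|S|-1)\|f_S\|_{2,Q}^2\geq0,
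\end{equation}
and we have
\begin{equation}\label{defect2}
  \|\rho\|_{2,Q}^2\leq D,\qquad \|f_i\|_{2,Q}^2\geq\E_QV_{B_i}-D.
\end{equation}

Revealing the blocks in order writes $\Delta_Q$ as a sum of the martingale differences $\E_{B_{i+1}\cup\dots\cup B_N}\Delta_{B_i}$. The conditional variance of the $i$th one is at most $\E_{B_i\cup\dots\cup B_N}V_{B_i}$. Hence the Burkholder--Rosenthal inequality \cite{Bu} gives
\begin{equation}\label{rosenthal}
  \|\Delta_Q\|_{24}\leq C\Big(\sum_i\|V_{B_i}\|_{12}\Big)^{1/2}+C\Big(\sum_i\|\Delta_{B_i}\|_{24}^{24}\Big)^{1/24}.
\end{equation}
Here the norms may all be taken conditional on the disorder outside any set containing $Q$.

We translate only in the first coordinate direction $e_1$ of $\RR^n$, and we write $\psi_v=\phi_v\cdot e_1$. For $s:\ZZ^d\to\RR$ vanishing outside $\Lambda$, let
\[
  \mE(s)=\sum_{u\sim v}(s_u-s_v)^2,\qquad X_s=\sum_{u\sim v}(s_u-s_v)(\psi_u-\psi_v),
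\]
each edge being counted once. For a function $f$ of the disorder, let $f^s$ be its value after each $\omega_v$ has been translated by $s_ve_1$. This operation preserves the law of the disorder, and
\begin{equation}\label{shear}
  H^s(\phi+se_1)=H(\phi)+X_s+\tfrac12\mE(s).
\end{equation}
The use of \eqref{shear} to bound $X_s$ comes from \cite{DEHP}.

\begin{lemma}\label{translate}
Suppose $s$ is supported in $Q\cap\Lambda$. Then for $q\geq1$,
\begin{equation}\label{Xbound}
  \|X_s\|_{2q}^2\leq C\,\mE(s)\left(\|\Delta_Q\|_q+q/\beta\right),
\end{equation}
where the norms are either unconditional, or conditional on the disorder outside any set containing $Q$. Moreover
\begin{equation}\label{Fsbound}
  \|F^s-F\|_{2,Q}^2\leq C\,\mE(s)\left(V_Q^{1/2}+1/\beta+\mE(s)\right).
\end{equation}
\end{lemma}

\begin{proof}
Write $\mE=\mE(s)>0$. Let $u>0$, $t=(8\mE u)^{1/2}$ and $\lambda=t/\mE$. For $\beta<\infty$, \eqref{shear} gives
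\[
  \mu\left(e^{-\beta\lambda X_s}\right)=\exp\left(\beta\left(F-F^{\lambda s}+\lambda^2\mE/2\right)\right),
\]
so $\mu(X_s\leq-t)\leq\exp(\beta(F-F^{\lambda s}-4u))$. For $\beta=\infty$, \eqref{shear} shows that $X_s\leq-t$ forces $F-F^{\lambda s}\geq4u$. Under $\P_Q$ the variables $F$ and $F^{\lambda s}$ have the same law, so $\P_Q(F-F^{\lambda s}\geq2u)\leq\P_Q(|\Delta_Q|\geq u)$. Treating $-s$ in the same way, we get
\[
  \P_Q\left(X_s^2\geq8\mE u\right)\leq2\P_Q(|\Delta_Q|\geq u)+2e^{-2\beta u}.
\]
Integration yields \eqref{Xbound}.

By \eqref{shear} and Jensen's inequality, $F^{\pm s}-F\leq\mu(|X_s|)+\mE/2$. Also $F-F^s$ has the same law under $\P_Q$ as $F^{-s}-F$. Therefore $\|F^s-F\|_{2,Q}^2\leq4\|X_s\|_{2,Q}^2+\mE^2$, and \eqref{Fsbound} follows from \eqref{Xbound} with $q=1$.
\end{proof}

Let $\bar\psi_P$ denote the average of $\psi$ over $P$, and let $\osc_P=\max_{u,v\in P}|\psi_u-\psi_v|$. The \emph{children} of a dyadic cube are the $2^d$ cubes obtained by halving it. The next lemma, proved in Section \ref{greenproof}, is a variant of the multiscale decomposition of the Green function in \cite{DEHP}.

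\begin{lemma}\label{green}
Let $P$ be a dyadic cube of side $r\geq2$, let $P'$ be a child of $P$, and put $r_k=2^{k+2}r$. There are nonrandom functions $s_k$, $k\geq0$, only finitely many of them nonzero, such that
\[
  \bar\psi_{P'}-\bar\psi_P=\sum_{k\geq0}X_{s_k},\qquad \mE(s_k)\leq Cr^2r_k^{-d}.
\]
The function $s_k$ is supported in the intersection of $\Lambda$ with the cube of side $r_k$ concentric with $P$.
\end{lemma}

We will combine this with the following bound. Let $Q$ be a dyadic cube of side $m$. Telescoping along the successive subdivisions of $Q$, and bounding each maximum by an $\ell^q$ sum, we obtain
\begin{equation}\label{chain}
  \|\osc_Q\|_q\leq2\sum_{r=2,4,\dots,m}\left(\frac{2m}r\right)^{d/q}\max_{P,P'}\|\bar\psi_{P'}-\bar\psi_P\|_q.
\end{equation}
Here $P\subset Q$ ranges over cubes of side $r$ and $P'$ over their children. The norms may be conditional.

\section{A Gain at Each Scale.}\label{gain}

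Let $R$ be a large power of $2$ and let $Q_0$ be a cube of side $R^2$. We will bound conditional variances deep inside $Q_0$ for all but extremely few configurations outside $Q_0$. We must exclude those which tilt the surface strongly.

For a dyadic cube $P\subset Q_0$ of side $2\leq r\leq R^{1/3}$ and a child $P'$, put
\[
  X^{far}_{P,P'}=\sum_{k:\,r_k>R}X_{s_k},
\]
in the notation of Lemma \ref{green}. We call the configuration outside $Q_0$ \emph{tame} if
\begin{equation}\label{tame}
  \|X^{far}_{P,P'}\|_{48,Q_0}\leq rR^{-d/8}\qquad\text{for all such }P,P'.
\end{equation}

\begin{lemma}\label{tameprob}
The configuration outside $Q_0$ is tame with probability at least $1-Ke^{-cR^{1/4}}$.
\end{lemma}

\begin{proof}
By \eqref{subg}, \eqref{Xbound} and Lemma \ref{green} we have $\|X_{s_k}\|_{2q}\leq Kq^{1/2}rr_k^{-d/4}$. Summing over $k$ gives $\|X^{far}_{P,P'}\|_{2q}\leq Kq^{1/2}rR^{-d/4}$. For $q\geq24$, Jensen's inequality gives the same bound for the $L^{2q}$ norm of the left side of \eqref{tame}. Now use Markov's inequality with $q=cR^{d/4}$, and sum over the polynomially many pairs $P,P'$.
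\end{proof}

Using \eqref{subg}, fix $M\geq4+800/\beta^2$, independent of $L$, such that $\|\Delta_{\{v\}}\|_{24,\{v\}}^2\leq M$ for all $v$. The main step of the paper is the following.

\begin{proposition}\label{main}
There are absolute constants $\delta\in(0,1/2)$ and $J$, a power of $2$, with the following property. Let $R$ be large and let the configuration outside $Q_0$ be tame. Let $B$ be a cube of side $\ell=J^j\leq R^{1/3}$ lying in the cube of side $R^2/2$ concentric with $Q_0$. Then
\[
  \|V_B\|_{12,Q_0}\leq M\ell^{d-\delta}.
\]
\end{proposition}

\begin{remark}
Here is the plan. By \eqref{defect}, the variance per unit volume cannot increase when we pass from blocks of side $\ell$ to a cube $Q$ of side $J\ell$. If it does not decrease either, then $F$ is nearly a sum of independent terms $f_i$, one for each block. Because $d<4$, we can translate the middle of the surface by much more than its oscillation over a block, at a cost which is small compared to $V_Q^{1/2}$. So most $f_i$ are nearly translation invariant, and each of them depends on the medium at many different heights. But then two adjacent blocks can independently require the surface to visit two incompatible heights.
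\end{remark}

We begin with the last step of this plan. For a function $f$ of the disorder in one block, let $f^h$ be its value after all the $\omega_v$ in that block have been translated by $he_1$.

\begin{lemma}\label{stripes}
For each $A\geq1$ there exists $\vartheta\in(0,1/100)$, depending only on $A$, as follows. Fix the disorder outside a partitioned cube $Q$, and use the notation \eqref{hoeff}. Let $i\neq i'$, $\Xi>200/\beta^2$ and $h\geq4$. Then the following cannot all hold:
\begin{itemize}
\item[(a)] $\|\rho\|_{2,Q}^2\leq\vartheta\,\Xi$;
\item[(b)] $\|f\|_{2,Q}^2\geq\Xi/2$ and $\|f\|_{4,Q}^2\leq3A\,\Xi$, for $f=f_i$ and $f=f_{i'}$;
\item[(c)] $\|f^h-f\|_{2,Q}^2\leq10^{-4}\,\Xi$, for $f=f_i$ and $f=f_{i'}$;
\item[(d)] $\E_Q\osc_{B_i\cup B_{i'}}^4\leq\vartheta h^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose they all hold. All probabilities and norms in this proof are conditional on the disorder outside $Q$. For $k\in\ZZ/4\ZZ$ define the union of stripes
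\[
  S_k=\{x\in\RR^n:\ x_1\in[kh,(k+1)h)+4h\ZZ\}.
\]
Let $\partial_{i,k}f$ be the new value of $f$ minus its old value, when the restrictions of $\omega_v$ to $S_k$, $v\in B_i$, are resampled independently. Put $a_k=\|\partial_{i,k}f_i\|_2$.

The restrictions to the four sets $S_k$ are independent. So the Efron--Stein inequality and (b) give $\frac12\sum_ka_k^2\geq\Xi/2$, and hence $\max_ka_k\geq\Xi^{1/2}/2$. Translation by $he_1$ permutes the $S_k$ cyclically, so (c) gives
\[
  |a_k-a_{k+1}|\leq2\|f_i^h-f_i\|_2\leq\Xi^{1/2}/50.
\]
It follows that $a_k\geq\Xi^{1/2}/3$ for every $k$. The same argument applies to $f_{i'}$.

Let $Y=\partial_{i,0}f_i$ and $Y'=\partial_{i',2}f_{i'}$. These are independent and symmetric. Their second moments are at least $\Xi/9$, and by (b) their fourth moments are at most $144A^2\Xi^2$. By the Paley--Zygmund inequality, each of them is at least $\Xi^{1/2}/6$ with probability at least $p_0:=(10^5A^2)^{-1}$. Now $\partial_{i,0}F=Y+\partial_{i,0}\rho$, and $\|\partial_{i,0}\rho\|_2^2\leq4\vartheta\Xi$ by (a). The same holds for $\partial_{i',2}F$. Chebyshev's inequality therefore gives
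\begin{equation}\label{both}
  \P_Q\left(\partial_{i,0}F\geq\Xi^{1/2}/12\ \text{ and }\ \partial_{i',2}F\geq\Xi^{1/2}/12\right)\geq p_0^2-1152\vartheta.
\end{equation}

On the other hand, consider a surface whose oscillation over $B_i\cup B_{i'}$ is less than $h/2$. The distance between $S_0$ and $S_2$ is $h\geq h/2+2$. So this surface cannot come within distance $1$ both of $S_0$ over $B_i$ and of $S_2$ over $B_{i'}$. Its energy is thus unchanged by at least one of the two resamplings.

Suppose $\mu$ gives mass at least $2/3$ to such surfaces. Then one of the two resamplings preserves the energy on a set of $\mu$-mass at least $1/3$. That resampling increases $F$ by at most $(\log3)/\beta$, which is less than $\Xi^{1/2}/12$. Hence the event in \eqref{both} forces $\mu(\osc_{B_i\cup B_{i'}}\geq h/2)>1/3$. By (d) and Markov's inequality this has probability at most $48\vartheta$. We get a contradiction if $\vartheta<p_0^2/1200$.
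\end{proof}

We now set up the induction for Proposition \ref{main}. Fix a tame configuration outside $Q_0$. For the rest of this section $\|\cdot\|_q$ means $\|\cdot\|_{q,Q_0}$. We will choose $J\geq16$ and $\gamma\in(0,J^{-3})$, and define $\delta$ by $J^{-\delta}=1-\gamma$. Whatever the choice, $\delta<1/2$ and $J^\delta\leq2$.

Let $Q_j$ be the cube of side $R^2-4jR$ concentric with $Q_0$. For large $R$ it contains the concentric cube of side $R^2/2$ whenever $J^j\leq R^{1/3}$. The induction hypothesis is
\begin{equation}\label{Hj}
  \|V_B\|_{12}\leq MJ^{i(d-\delta)}\quad\text{for all $i\leq j$ and all cubes $B\subset Q_j$ of side $J^i$}.
\end{equation}
For $j=0$ this holds by the choice of $M$. Assume it holds for some $j$ with $J^{j+1}\leq R^{1/3}$, and put
\[
  \ell=J^j,\qquad \sigma^2=M\ell^{d-\delta},\qquad w=\sigma^{1/2}\ell^{1-d/2}.
\]
The length $w$ is the height at which the elastic energy of a block is of order $\sigma$. Also put
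\[
  \sigma_r=\sigma\,(r/\ell)^{d/2-1/4}\ \text{ for }r\leq\ell,\qquad \sigma_r=\sigma\,(r/\ell)^{d/2}\ \text{ for }r\geq\ell.
\]
Note that $\sigma_r^2\geq M$ for $r\geq1$.

\begin{lemma}\label{regularity}
Under \eqref{Hj} the following hold, with $C$ independent of $J$ and $\gamma$.

(i) $\|\Delta_B\|_{24}\leq C\sigma_r$ for every dyadic cube $B\subset Q_j$ of side $r$.

(ii) $\|\osc_B\|_{48}\leq Cw$ for every cube $B\subset Q_{j+1}$ of side $2\ell$.
\end{lemma}

\begin{proof}
(i) Partition $B$ into cubes of side $J^i$, where $i\leq j$ is maximal with $J^i\leq r$. By \eqref{defect}, \eqref{Hj} and the bounds $J^\delta\leq2$ and $\delta<1/2$, we get $\|V_B\|_{12}\leq2\sigma_r^2$.

Let $m(r)$ be the maximum of $\|\Delta_B\|_{24}$ over cubes $B\subset Q_j$ of side $r$. For any power of two $J_0$, \eqref{rosenthal} gives
\[
  m(J_0r)\leq CJ_0^{d/2}\sigma_r+CJ_0^{d/24}m(r).
\]
We have $\sigma_{J_0r}\geq J_0^{d/2-1/4}\sigma_r$ and $d/24<d/2-1/4$. So for a large absolute $J_0$,
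\[
  \frac{m(J_0r)}{\sigma_{J_0r}}\leq C+\frac12\,\frac{m(r)}{\sigma_r}.
\]
For $r<J_0$, revealing one site at a time shows $m(r)\leq J_0^dM^{1/2}\leq J_0^d\sigma_r$. Iteration proves (i).

(ii) Let $P\subset B$ be a dyadic cube of side $2\leq r\leq2\ell$, with child $P'$, and apply Lemma \ref{green}. If $r_k\leq R$, the cube supporting $s_k$ lies in $Q_j$. Then \eqref{Xbound}, part (i) and the bound $24/\beta\leq M^{1/2}$ give
\[
  \|X_{s_k}\|_{48}\leq Crr_k^{-d/2}\sigma_{r_k}^{1/2}\leq C2^{-kd/4}r^{1-d/2}\sigma_r^{1/2}\leq C2^{-kd/4}w\,(r/\ell)^{1/8}.
\]
In the last step we used $1-d/4-1/8\geq1/8$. For the remaining terms, note that $R\geq\ell^3$ and $w\geq\ell^{1-d/4-1/8}$. So \eqref{tame} gives
\[
  \|X^{far}_{P,P'}\|_{48}\leq r\ell^{-3d/8}\leq w\,r/\ell.
\]
Altogether $\|\bar\psi_{P'}-\bar\psi_P\|_{48}\leq Cw(r/\ell)^{1/8}$. Since $d/48\leq1/16$, the sum in \eqref{chain} is at most $Cw$.
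\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Assume \eqref{Hj}. Let $Q\subset Q_{j+1}$ be a cube of side $J\ell$, partitioned into $N=J^d$ blocks $B_i$ of side $\ell$. Put
\[
  \Xi=V_Q/N,\qquad U_i=\E_QV_{B_i}.
\]
These are functions of the disorder outside $Q$, and $\|U_i\|_{12}\leq\sigma^2$. Since $(1-\gamma)N\sigma^2=M(J\ell)^{d-\delta}$, the induction step will follow once we derive a contradiction from
\begin{equation}\label{nogain}
  \|\Xi\|_{12}>(1-\gamma)\sigma^2.
\end{equation}

\emph{Step 1: the constants.} Let $Q'$ be the cube of side $J\ell/2$ concentric with $Q$. Tile it by $N/4^d$ cubes $P$ of side $2\ell$. In each tile select two distinct blocks $B_i$ and $B_{i'}$, and set
\[
  W_P=\ell^{2d-4}\,\E_Q\osc_P^4+\|f_i\|_{4,Q}^2+\|f_{i'}\|_{4,Q}^2.
\]
By \eqref{hoeff} and Jensen's inequality, the $L^{12}$ norm of $\|f_i\|_{4,Q}^2$ is at most $\|\Delta_{B_i}\|_{24}^2$. Also $\ell^{2d-4}w^4=\sigma^2$. So Lemma \ref{regularity} provides an absolute constant $A\geq1$, independent of $J$ and $\gamma$, with
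\[
  \|W_P\|_{12}\leq A\sigma^2/4.
\]
Let $\vartheta$ be given by Lemma \ref{stripes} for this $A$. Step 4 fixes $J$ in terms of $A$ and $\vartheta$ only, and $\gamma$ is chosen after $J$.

\emph{Step 2: near equality.} By \eqref{defect}, $N^{-1}\sum_iU_i=\Xi+D/N$, and the left side has $L^{12}$ norm at most $\sigma^2$. Both terms on the right are nonnegative, so \eqref{nogain} implies
\[
  \|D/N\|_{12}^{12}\leq\sigma^{24}-\|\Xi\|_{12}^{12}\leq12\gamma\sigma^{24}.
\]
For $i\neq k$, the triangle inequality and \eqref{nogain} give $\|(U_i+U_k)/2\|_{12}\geq(1-N\gamma/2)\sigma^2$. By Clarkson's inequality,
\[
  \|(U_i-U_k)/2\|_{12}^{12}\leq\sigma^{24}-\|(U_i+U_k)/2\|_{12}^{12}\leq6N\gamma\sigma^{24}.
\]
Therefore, if $\gamma$ is small enough in terms of $J$ and $\vartheta$, the variable $G=D+\max_i|U_i-\Xi|$ satisfies
\[
  \|G\|_{12}\leq\vartheta\sigma^2/4.
\]

We also note that every block meets $\Lambda$. Otherwise some $U_i$ would vanish, giving $\|\Xi\|_{12}\leq(1-1/N)\sigma^2$, contrary to \eqref{nogain}. As $\Lambda$ is a box, it then contains all blocks outside the outermost layer of $Q$.

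\emph{Step 3: fixing the disorder outside $Q$.} Let $\overline W$ be the average of the $W_P$ over the tiles, and let
\[
  W=\frac{\overline W}A+\frac G\vartheta+\ell^{2d-4}+\frac{200}{\beta^2}.
\]
Since $\sigma^2\geq M\ell^{d-1/2}\geq M\max(1,\ell^{2d-4})$, the last two terms add up to at most $\sigma^2/4$. Hence $\|W\|_{12}\leq3\sigma^2/4<\|\Xi\|_{12}$, so $W<\Xi$ with positive probability. Fix a configuration outside $Q$ for which this holds. Then
\begin{equation}\label{chosen}
  \overline W<A\,\Xi,\qquad G<\vartheta\,\Xi,\qquad \Xi>\ell^{2d-4},\qquad \Xi>200/\beta^2.
\end{equation}
By \eqref{defect2},
\begin{equation}\label{chosen2}
  \|\rho\|_{2,Q}^2\leq\vartheta\,\Xi,\qquad \|f_i\|_{2,Q}^2\geq\Xi-G\geq\Xi/2\quad\text{for all }i.
\end{equation}
Define $h>0$ by
\begin{equation}\label{hdef}
  \vartheta h^4=3A\,\Xi\,\ell^{4-2d}.
\end{equation}
Then $h\geq4$, by \eqref{chosen} and $\vartheta<1/100$.

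\emph{Step 4: translation.} Choose $s$ equal to $h$ on $Q'$, vanishing outside $Q$ and on its outermost layer of blocks, and with $|s_u-s_v|\leq Ch/(J\ell)$ for $u\sim v$. By Step 2 it is supported in $Q\cap\Lambda$. Since $A$ and $\vartheta$ are absolute,
\[
  \mE(s)\leq Ch^2(J\ell)^{d-2}\leq CJ^{d-2}\,\Xi^{1/2}.
\]
We have $V_Q^{1/2}=J^{d/2}\Xi^{1/2}$ and $1/\beta\leq\Xi^{1/2}$. So \eqref{Fsbound} gives
\begin{equation}\label{cheap}
  \|F^s-F\|_{2,Q}^2\leq CJ^{(d-4)/2}N\,\Xi\leq CJ^{-1/2}N\,\Xi.
\end{equation}

The translation acts on each block separately and preserves its law. Hence the first order Hoeffding components of $F^s$ are the $f_i^s$, and $f_i^s=f_i^h$ for $B_i\subset Q'$. By orthogonality,
\[
  \sum_{B_i\subset Q'}\|f_i^h-f_i\|_{2,Q}^2\leq CJ^{-1/2}N\,\Xi.
\]
We fix $J$ so large that, as a consequence, condition (c) of Lemma \ref{stripes} fails for the selected blocks in at most a third of the tiles. By \eqref{chosen}, at most a third of the tiles have $W_P>3A\,\Xi$. Choose a tile of neither kind. Its selected blocks satisfy (c). They satisfy (a) and (b) by \eqref{chosen2} and the bound on $W_P$, and (d) by that bound and \eqref{hdef}. This contradicts Lemma \ref{stripes} and completes the induction.
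\end{proof}

\section{Concentration and Roughness for the Manifold.}\label{proofs}

Put $\ep=\delta/48$. Theorem \ref{conc} is the special case of the next proposition in which $Q$ is a cube of side $L$ containing $\Lambda$.

\begin{proposition}\label{local}
For every cube $Q$ of side $r$ and every $t>0$,
\[
  \P\left(|\Delta_Q|>t\,r^{\frac d2-2\ep}\right)\leq Ke^{-ct}.
\]
\end{proposition}

\begin{proof}
If $Q\subset Q'$ then $\Delta_Q=\Delta_{Q'}-\E_Q\Delta_{Q'}$. So by Jensen's inequality we may assume that $Q$ is dyadic, and by \eqref{subg} we may assume that $r$ is large. Let $R$ be the largest power of $2$ with $R\leq r^{1/4}$. Let $\ell$ be the largest power of $J$ with $\ell\leq R^{1/3}$. Thus $r^{1/12}/C\leq\ell\leq r^{1/12}$.

Partition $Q$ into blocks $B$ of side $\ell$. For each block let $\hat B$ be the concentric cube of side $R^2$, and let $\mT_B$ be the event that the configuration outside $\hat B$ is tame. Call $B$ \emph{interior} if $\hat B\subset Q$. The other blocks make up a fraction at most $Cr^{-1/2}$ of the total. By Lemma \ref{tameprob} and Markov's inequality, the disorder outside $Q$ satisfies
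\begin{equation}\label{goodout}
  \P_Q(\mT_B^c)\leq e^{-cr^{1/16}}\qquad\text{for all interior }B,
\end{equation}
except on an event of probability at most $Ke^{-cr^{1/16}}$. Fix a configuration outside $Q$ satisfying \eqref{goodout}, and let $|\theta|\leq r^{-d/2+1/48}$.

We have $(e^{x/2}-1)^2\leq x^2+|x|^3e^{|x|}$ and $|\theta|\ell^{3d/2}\leq1$. So \eqref{subg} gives
\[
  \Var_B\left(e^{\theta F/2}\right)\leq e^{\theta\E_BF}\,\E_B\left(e^{\theta\Delta_B/2}-1\right)^2\leq K\theta^2e^{\theta\E_BF}(V_B+1).
\]
By the Efron--Stein inequality,
\begin{equation}\label{ESexp}
  \Var_Q\left(e^{\theta F/2}\right)\leq K\theta^2\sum_B\E_Q\left[e^{\theta\E_BF}(V_B+1)\right].
\end{equation}
Since $V_B\leq2\kappa\ell^d$ and $e^{\theta\E_BF}\leq\E_Be^{\theta F}$, each term of the sum is at most $K\ell^d\,\E_Qe^{\theta F}$.

For interior $B$ we can do better. Note that $\theta^2|\hat B|\leq1$. So on $\mT_B$, the Cauchy--Schwarz inequality, \eqref{subg} and Proposition \ref{main} give
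\[
  \E_{\hat B}\left[e^{\theta\E_BF}(V_B+1)\right]\leq\left(\E_{\hat B}e^{2\theta F}\right)^{1/2}\|V_B+1\|_{2,\hat B}\leq K\ell^{d-\delta}\,\E_{\hat B}e^{\theta F}.
\]
The contribution of $\mT_B^c$ is at most $K\ell^d\,\E_Q[e^{\theta F};\mT_B^c]$. By \eqref{subg} and \eqref{goodout},
\[
  \E_Q\left[e^{\theta F};\mT_B^c\right]\leq\left(\E_Qe^{2\theta F}\right)^{1/2}\P_Q(\mT_B^c)^{1/2}\leq e^{2\kappa r^{1/24}-cr^{1/16}/2}\,\E_Qe^{\theta F},
\]
and the factor in front is less than $\ell^{-\delta}$ for large $r$. Inserting these bounds in \eqref{ESexp}, we find
\begin{equation}\label{poinc}
  \Var_Q\left(e^{\theta F/2}\right)\leq b_r\theta^2\,\E_Qe^{\theta F},\qquad b_r=Kr^{d-\delta/12},
\end{equation}
where we take $K\geq1$.

From here the argument is standard (see \cite{BR}). Since $\delta<1/2$, the range of $\theta$ in \eqref{poinc} includes $|\theta|\leq\frac12b_r^{-1/2}$. For such $\theta$, the function $g(\theta)=\log\E_Qe^{\theta\Delta_Q}$ satisfies
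\[
  g(\theta)\leq2g(\theta/2)-\log(1-b_r\theta^2)\leq2g(\theta/2)+2b_r\theta^2.
\]
Iterating, and using $g(\theta)=O(\theta^2)$ as $\theta\to0$, we get $g(\theta)\leq4b_r\theta^2\leq1$. Hence $\P_Q(|\Delta_Q|>tb_r^{1/2})\leq2e^{1-t/2}$. Adding the probability that \eqref{goodout} fails, we obtain
\[
  \P\left(|\Delta_Q|>t\,r^{\frac d2-2\ep}\right)\leq Ke^{-ct}+Ke^{-cr^{1/16}}.
\]
This proves the claim for $t\leq r^{1/16}$. For $t>r^{1/16}$, \eqref{subg} bounds the probability by $2\exp(-ct^2r^{-4\ep})$. This is at most $2e^{-ct}$, because $4\ep<1/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
By Proposition \ref{local}, $\|\Delta_B\|_q\leq Kqm^{d/2-2\ep}$ for every cube $B$ of side $m$ and every $q\geq1$. Let $P$ be a dyadic cube of side $m\geq 2$, with child $P'$. Then \eqref{Xbound} and Lemma \ref{green} give
\[
  \|\bar\psi_{P'}-\bar\psi_P\|_{2q}\leq Kq^{1/2}\sum_{k\geq0}m\,(2^km)^{-\frac d4-\ep}\leq Kq^{1/2}m^{\frac{4-d}4-\ep}.
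\]
We may assume that $Q$ is dyadic. For $q\geq24$ we have $d/(2q)\leq1/16$, while $(4-d)/4-\ep\geq1/8$. So \eqref{chain} yields
\[
  \|\osc_Q\|_{2q}\leq Kq^{1/2}r^{\frac{4-d}4-\ep}.
\]
These moment bounds imply the stated tail for the first coordinate of $\phi$. The other coordinates are treated identically. For the last assertion, take a cube of side $L$ containing $\Lambda$; it includes a site where $\phi$ vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chaos}]
The gradient of $F$ with respect to $\omega_v$ is the function $y\mapsto\mu(b(y-\phi_v))$. This is also true a.s. when $\beta=\infty$, because $F$ is concave and Lipschitz in the noise and every minimizer supplies a supergradient. Therefore
\[
  q(t):=\E\sum_{v\in\Lambda}\Gamma(\phi_v-\phi_v^t)
\]
is the expected inner product of the gradients of $F$ at times $0$ and $t$ of the Ornstein--Uhlenbeck flow of the noise. By the Wiener chaos expansion, $q$ is nonnegative and nonincreasing, and $\Var F=\int_0^\infty e^{-t}q(t)\,dt$ (see \cite{Ch}). Hence $(1-e^{-t})q(t)\leq\Var F$, which is at most $KL^{d-4\ep}$ by Theorem \ref{conc}.
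\end{proof}

\section{Proof of Lemma \ref{green}.}\label{greenproof}

Let $G(u,x)$ be the Green function of the graph Laplacian on $\Lambda$ with zero boundary values, extended by zero to $\ZZ^d\times\ZZ^d$. We first check the standard estimate
\begin{equation}\label{gradG}
  |G(u,x)-G(u',x)|\leq C(1+|u-x|)^{1-d}\qquad\text{for }u\sim u'.
\end{equation}
For $d=1$ it follows from the explicit formula for $G$. Let $d\in\{2,3\}$; we may assume $u,u'\in\{0,\dots,L\}^d$ and $x\in\Lambda$. In the Fourier integral for the continuous time heat kernel $p_t(z)$ on $\ZZ^d$, shift the contour by $i(1+t)^{-1/2}z/|z|$. For a unit lattice vector $e$ this gives
\[
  |p_t(z+e)-p_t(z)|\leq C(1+t)^{-(d+1)/2}e^{-|z|/\sqrt{1+t}}.
\]
The heat kernel of $\Lambda$ is a signed sum of $p_t(u-x')$ over the images $x'$ of $x$ under repeated reflection in the faces of $[0,L]^d$. Each image is at least as far from $u$ as $x$ is, and each period cell of side $2L$ contains $2^d$ of them. So for $t\leq L^2$ the gradient of this kernel is at most
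\[
  C(1+t)^{-(d+1)/2}e^{-|u-x|/(2\sqrt{1+t})}.
\]
For $t\geq L^2$ the expansion in sines bounds the gradient by $CL^{-d-1}e^{-t/L^2}$. Integrating over $t$ proves \eqref{gradG}.

Now let
\[
  f=|P'|^{-1}1_{P'}-|P|^{-1}1_P,\qquad g(x)=\sum_uf(u)G(u,x).
\]
Then $g$ vanishes outside $\Lambda$, and its negative Laplacian equals $f$ on $\Lambda$. Since $\psi$ also vanishes outside $\Lambda$, summation by parts gives
\[
  \bar\psi_{P'}-\bar\psi_P=\sum_uf(u)\psi_u=X_g.
\]
By spreading the mass of $P'$ over $P$ one coordinate at a time, we can write $f$ as the divergence of a flow along the edges of $P$ which is bounded by $Cr^{1-d}$. So \eqref{gradG} yields
\begin{equation}\label{gbound}
  |g(x)|\leq Cr^{1-d}\sum_{u\in P}(1+|u-x|)^{1-d}\leq Cr\,(r+\dist(x,P))^{1-d}.
\end{equation}

Choose functions $\tau_k:\ZZ^d\to[0,1]$ whose gradients are bounded by $C/r_k$. We take $\tau_k=1$ on the cube of side $r_k/2$ concentric with $P$, and $\tau_k=0$ outside the concentric cube of side $r_k$. Put $\zeta_0=\tau_0$ and $\zeta_k=\tau_k-\tau_{k-1}$ for $k\geq1$, and let $s_k=\zeta_kg$. Then $\sum_ks_k=g$, only finitely many terms are nonzero, and the supports are as claimed.

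It remains to bound the energies. For any $\zeta$ and any edge $\{u,v\}$,
\[
  (\zeta_ug_u-\zeta_vg_v)^2=(g_u-g_v)(\zeta_u^2g_u-\zeta_v^2g_v)+g_ug_v(\zeta_u-\zeta_v)^2.
\]
Summing over edges, we obtain
\[
  \mE(s_k)=\sum_u\zeta_k(u)^2g(u)f(u)+\sum_{u\sim v}g(u)g(v)\left(\zeta_k(u)-\zeta_k(v)\right)^2.
\]
The first sum vanishes for $k\geq1$, and for $k=0$ it is at most $Cr^{2-d}$ by \eqref{gbound}. The second sum has at most $Cr_k^d$ nonzero terms, and by \eqref{gbound} each is at most $Cr^2r_k^{2-2d}r_k^{-2}$. Hence $\mE(s_k)\leq Cr^2r_k^{-d}$. \qed

\begin{remark}
The essential use of $d\leq3$ is the factor $J^{(d-4)/2}$ in \eqref{cheap}, and some restriction on $d$ is necessary. Take $\beta=\infty$ and smoothed white noise with $b\geq0$, $b\not\equiv0$. Projection on the first Wiener chaos gives
\[
  \Var F\geq\sum_{v\in\Lambda}\|\E\,b(\cdot-\phi_v)\|_2^2.
\]
For $d\geq5$ the heights are tight \cite{DEHP}, so the right side is of order $L^d$. Our proof does not cover the marginal dimension $d=4$. It also does not cover lattice minimal cutsets, for which there is no identity like \eqref{shear}.
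\end{remark}

\end{document}
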